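\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}
\theoremstyle{definition}
\newtheorem*{mainone}{Main Theorem 1}
\newtheorem*{maintwo}{Main Theorem 2}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{definition}[prop]{Definition}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
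\newcommand{\End}{\operatorname{End}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\W}{\mathrm W}
\newcommand{\V}{\mathrm V}
\newcommand{\RR}{\mathcal R}
\newcommand{\RB}{\overline{\mathcal R}}
\newcommand{\II}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\tphi}{\widetilde\phi}

\title{An $\ell$-modular local Langlands correspondence\\ for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be a symplectic, odd special orthogonal or unitary group over a $p$-adic field, and $\ell\neq 2,p$ a prime, banal or not. To each enhanced $\ell$-modular Langlands parameter of $G$ we attach a tempered $\ell$-adic representation, and we prove that the reductions of these representations form a basis of the rational Grothendieck group of $\ell$-modular representations of $G$. We deduce a bijection between irreducible $\ell$-modular representations and enhanced parameters. For unitary and odd orthogonal groups, this gives the exact number of irreducible representations with a given Fargues--Scholze parameter.
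\end{abstract}

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ whose residue field has $q$ elements, and let $\ell$ be an odd prime other than $p$. All representations are smooth. Those over $\Ql$ are called $\ell$-adic, and those over $\Fl$ are called $\ell$-modular.

Vign\'eras \cite{V01} parametrized the irreducible $\ell$-modular representations of $\GL_n(F)$ by the nilpotent Deligne $\Fl$-representations which are semisimple on the Weil group. Kurinczuk and Matringe \cite{KM} call these \emph{$\V$-parameters}. They classified them, along with the non-nilpotent Deligne representations, and showed how to modify the correspondence so that it preserves local factors.

Much less is known for classical groups. Fargues and Scholze \cite{FS} attach a semisimple parameter to each irreducible $\ell$-modular representation, but do not describe the fibres of this map. The cuspidal representations were constructed for odd $p$ in \cite{KSt}, and groups of rank one have been studied in detail \cite{Ku,HV}. For banal $\ell$, Droschl \cite{Dr} proves that irreducible representations lift to characteristic zero, and there is a correspondence in families \cite{DHKM2}. When $\ell$ is not banal, the reduction of a discrete series representation can acquire cuspidal constituents, and even the supercuspidal support need not be unique. To our knowledge, the irreducible representations had been neither parametrized nor counted in this case, outside of small rank.

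In this work we do so, in every rank and every depth, for every $p$ and every odd $\ell\ne p$. We now give the definitions needed to state our results.

Let $G$ be one of the following groups. It comes with a field $E$, a dimension $d$ and a sign $b$.
\[
\begin{array}{c|c|c|c}
G&E&d&b\\ \hline
\Sp_{2n}(F)&F&2n+1&+1\\
\SO_{2n+1}(F),\text{ split or not}&F&2n&-1\\
\Un_n(F),\text{ quasi-split or not}&[E:F]=2&n&(-1)^{n-1}
\end{array}
\]
Put $e=1$ if $G$ is quasi-split and $e=-1$ otherwise. A $\V$-parameter of the Weil group $\W_E$ is a sum of indecomposable ones, written $\Psi\boxtimes S_a$ with $\Psi$ irreducible and $a\geq1$. A \emph{$\V$-parameter for $G$} is one of dimension $d$ which is conjugate self-dual of sign $b$, with trivial determinant when $G$ is symplectic. Such a parameter $\phi$ has a component group $A_\phi$ with a distinguished element $z_\phi$. An \emph{enhancement} of $\phi$ is a character $\chi$ of $A_\phi$ such that $\chi(z_\phi)=e$. See Definition \ref{parameters}.

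By a theorem of Isaacs, each $\Psi$ has a unique lift $\widetilde\Psi$ with finite image whose character values lie in a cyclotomic field of conductor prime to $\ell$. Lifting each summand turns $\phi$ into a tempered $\ell$-adic parameter $\tphi$ with the same component group. The $\ell$-adic Langlands correspondence then gives an irreducible tempered representation $\pi(\tphi,\chi)$. It is integral, so it has a reduction $r_\ell(\pi(\tphi,\chi))$.

\begin{mainone}[Theorem \ref{basis}]
As $(\phi,\chi)$ runs over the enhanced $\V$-parameters for $G$, the classes $r_\ell(\pi(\tphi,\chi))$ form a $\mathbb Q$-basis of the rational Grothendieck group of finite length $\Fl$-representations of $G$.
\end{mainone}

In the language of finite groups, these tempered representations are a rational basic set. The model for this statement is the theorem of Geck and Hiss \cite{GH} on finite reductive groups.

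\begin{maintwo}[Theorem \ref{bijection} and Corollary \ref{count}]
There is a bijection
\[\V:\Irr(G,\Fl)\longrightarrow\{\text{enhanced $\V$-parameters for }G\}\]
such that $\pi$ occurs in $r_\ell(\pi(\tphi,\chi))$ whenever $\V(\pi)=(\phi,\chi)$.

If $G$ is unitary or odd orthogonal, the Fargues--Scholze parameter of $\pi$, composed with the standard representation, is the representation of $\W_E$ underlying $\phi$. Hence the number of irreducible $\ell$-modular representations with standard parameter $\Phi$ is the number of enhanced $\V$-parameters with underlying representation $\Phi$.
\end{maintwo}

The second paragraph uses the comparison of $\ell$-adic correspondences in \cite{DvHKZ}, and holds for symplectic groups whenever that comparison does. Both theorems use the classification of tempered representations in \cite{A13,Mok,KMSW,Ish}, as completed in \cite{AGIKMS}. They inherit the dependence of those works on the twisted weighted fundamental lemma.

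The proof takes place on elliptic elements. We show that, modulo induced representations, the reduction of a virtual representation is determined by its character on elliptic elements of pro-order prime to $\ell$. We do this both for $G$ and for the twisted general linear group. For the latter, Vign\'eras' classification gives a basis of the restricted characters. Twisted endoscopy carries this basis to the stable characters of classical groups, and ordinary endoscopy carries it to $G$.

The idea of transferring $\ell$-modular representations by Brauer characters is taken from Dat's work on the Jacquet--Langlands correspondence, with its appendix by Vign\'eras \cite{D12}. The tools we need are proved in Section \ref{brauer}. They combine Casselman's formula \cite{Cas}, the combinatorial lemma of \cite{BDK}, and the classical congruences between traces of $\ell$-power powers which underlie Witt vectors. The duality between the cocenter and modular representations recently obtained by He \cite{He} belongs to the same circle of ideas; we do not use it.

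Our result is weaker than Vign\'eras' theorem in two respects. We obtain a basis over $\mathbb Q$ and not over $\mathbb Z$. Also, although the basis is canonical once the $\ell$-adic correspondence is fixed, we do not prove that the bijection is unique. Both points would follow from a unitriangularity statement for the Aubert duals of our basis, like that of \cite{BDT} for finite groups. We leave this open.

\section{General Notations}

We fix a square root of $q$ in $\Ql$, and an isomorphism $\Ql\simeq\mathbb C$ which makes it positive. Harmonic analysis is carried to $\Ql$ by this isomorphism. The letter $R$ stands for $\Ql$ or $\Fl$. We let $\OO$ be the ring of integers of the maximal unramified extension of $\mathbb Q_\ell$ in $\Ql$. Its residue field is $\Fl$.

For a reductive $p$-adic group $\Gamma$, let $\RR(\Gamma,R)$ be the Grothendieck group of finite length $R$-representations, \emph{tensored with $\Ql$}. Let $\II(\Gamma,R)$ be the subspace spanned by properly parabolically induced representations, and $\RB(\Gamma,R)$ the quotient. A family of rational classes is a basis over $\Ql$ if and only if it is one over $\mathbb Q$.

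An element of $\RR(\Gamma,\Ql)$ is \emph{integral} if it is a linear combination of integral irreducible representations. Reduction $r_\ell$ is defined on such elements and commutes with parabolic induction. An irreducible representation is integral if and only if its cuspidal support is \cite[Corollary 1.6]{DHKM}. A cuspidal representation is integral if and only if its central character is \cite[II.4.12]{V96}.

We write $\Theta_X$ for the character of $X\in\RR(\Gamma,\Ql)$. An element of $\Gamma$ is \emph{compact} if it lies in a compact subgroup. A compact element is \emph{$\ell$-regular} if the closed subgroup it generates has pro-order prime to $\ell$. Such an element lies in an open compact subgroup of pro-order prime to $\ell$, on which a representation is determined by its reduction. Hence, for integral $X$,
\begin{equation}\label{easy}
r_\ell(X)=0\quad\Longrightarrow\quad\Theta_X=0\text{ on the $\ell$-regular compact elements.}
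\end{equation}

The standard Levi subgroups of $G$ are the groups $\GL_{n_1}(E)\times\dots\times\GL_{n_r}(E)\times G_0$, where $G_0$ has the same kind and the same $b$ and $e$ as $G$. Normalized induction is written $\tau_1\times\dots\times\tau_r\rtimes\pi_0$.

\section{Parameters}

\subsection{Irreducible representations of $\W_E$}

Let $\nu$ be the normalized absolute value of $\W_E$. For a representation $\Psi$ of $\W_E$, let $\Psi^*$ be its dual if $E=F$, and its conjugate dual otherwise. An irreducible $\Psi$ with $\Psi^*\simeq\Psi$ carries an invariant pairing, unique up to a scalar. Its symmetry defines the \emph{sign} of $\Psi$. Such a $\Psi$ has determinant of finite order, hence finite image.

\begin{lemma}\label{lift}
An irreducible $\Fl$-representation $\Psi$ of $\W_E$ has a unique $\ell$-adic lift $\widetilde\Psi$ with finite image whose character values lie in $\mathbb Q(\zeta_m)$ for some $m$ prime to $\ell$. We have $\widetilde{\Psi^*}=\widetilde\Psi^*$. If $\Psi^*\simeq\Psi$, then $\Psi$ and $\widetilde\Psi$ have the same sign.
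\end{lemma}
\begin{proof}
The image of $\Psi$ is finite, and the finite quotients of $\W_E$ are solvable. For a finite solvable group and odd $\ell$, each irreducible Brauer character has exactly one lift with values in such a field \cite[Theorem 1.2]{Is}. Two lifts with finite image factor through a common finite quotient, so the first assertion follows. Uniqueness gives the second.

For the last, scale the pairing on a stable lattice in $\widetilde\Psi$ so that it is integral and has nonzero reduction. The reduced pairing is nondegenerate because $\Psi$ is irreducible, and it has the same symmetry.
\end{proof}

\subsection{$\V$-parameters for classical groups}

For an irreducible $R$-representation $\Psi$ of $\W_E$, let $\Psi\boxtimes S_a$ be the nilpotent Deligne representation $\nu^{(1-a)/2}[0,a-1]\otimes\Psi$ of \cite{KM}. Its underlying representation of $\W_E$ is
\[\nu^{(1-a)/2}\Psi\oplus\nu^{(3-a)/2}\Psi\oplus\dots\oplus\nu^{(a-1)/2}\Psi.\]
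By \cite[Main Theorem 1]{KM}, a nilpotent $\W_E$-semisimple Deligne representation is uniquely a sum of these. We call such a sum a \emph{parameter}, or a \emph{$\V$-parameter} when $R=\Fl$. Put $(\Psi\boxtimes S_a)^*=\Psi^*\boxtimes S_a$. If $\Psi^*\simeq\Psi$, the \emph{sign} of $\Psi\boxtimes S_a$ is $(-1)^{a-1}$ times that of $\Psi$.

\begin{definition}\label{parameters}
\begin{enumerate}[(1)]
\item A parameter is \emph{discrete} if it is a sum of distinct $*$-stable indecomposable parameters. It is \emph{discrete of sign $b$} if moreover all of these have sign $b$.
\item A \emph{parameter for $G$} is a parameter of dimension $d$ of the form $\phi=\phi_1\oplus\phi_0\oplus\phi_1^*$, with $\phi_0$ discrete of sign $b$. If $G$ is symplectic we also require $\det\phi=1$.
\item The group $A_\phi$ is the $\mathbb F_2$-vector space with basis the isomorphism classes of $*$-stable indecomposable summands of $\phi$ of sign $b$. The element $z_\phi$ is the sum of those with odd multiplicity.
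\item An \emph{enhancement} of $\phi$ is a character $\chi$ of $A_\phi$ with $\chi(z_\phi)=e$.
\end{enumerate}
\end{definition}

Over $\Ql$ this is the usual description of enhanced Langlands parameters. For a $\V$-parameter $\phi=\bigoplus\Psi_i\boxtimes S_{a_i}$, put $\tphi=\bigoplus\widetilde\Psi_i\boxtimes S_{a_i}$. Lemma \ref{lift} shows that $\phi\mapsto\tphi$ is injective and respects $*$, signs and discreteness. When $E=F$ and $\phi^*=\phi$, the character $\det\tphi$ is the quadratic lift of $\det\phi$. So $\phi$ is a parameter for $G$ if and only if $\tphi$ is, and then $(A_\phi,z_\phi)=(A_{\tphi},z_{\tphi})$.

\subsection{The $\ell$-adic correspondence}

An $\ell$-adic parameter is \emph{tempered} if all its $\Psi_i$ are bounded over $\mathbb C$. We write $\pi(\phi)$ for the corresponding representation of a general linear group over $E$. Fix a Whittaker datum for the quasi-split form of $G$. The following is proved in \cite{A13,Mok,KMSW,Ish}.

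\begin{enumerate}[(E1)]
\item There is a bijection $(\phi,\chi)\mapsto\pi(\phi,\chi)$ from the enhanced tempered parameters for $G$ to its irreducible tempered representations. If $\phi=\phi_1\oplus\phi_0\oplus\phi_1^*$, with $(\phi_0,\chi_0)$ an enhanced parameter for $G_0$, then
\[\pi(\phi_1)\rtimes\pi(\phi_0,\chi_0)=\bigoplus_{\chi|A_{\phi_0}=\chi_0}\pi(\phi,\chi).\]
\end{enumerate}

The cuspidal support of a discrete series representation of $G$ consists of half-integral twists of conjugate self-dual cuspidal representations, together with a cuspidal representation of some $G_0$ \cite{Moe}. The centre of $G_0$ is compact, so this support is integral. By (E1), $\pi(\phi,\chi)$ is therefore integral whenever all the $\Psi_i$ have finite image.

A \emph{discrete pair} for $G$ is a pair $(\phi^+,\phi^-)$ of discrete parameters of sign $b$ whose sum $\phi$ is a parameter for $G$. Over $\Ql$ we put
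\[\Pi(\phi^+,\phi^-)=\sum_\chi\chi(s)\,\pi(\phi,\chi),\]
where $s\in A_\phi$ is the sum of the summands of $\phi^-$ and $\chi$ runs over the enhancements of $\phi$. This element is integral, and $\Pi(\phi^-,\phi^+)=e\,\Pi(\phi^+,\phi^-)$.

Let $\mathcal P(G,R)$ be the set of unordered discrete pairs over $R$, omitting those with $\phi^+=\phi^-$ when $e=-1$. We choose an ordering of each pair.

\begin{lemma}\label{fourier}
Let $\phi$ be a tempered parameter for $G$. The span of the $\pi(\phi,\chi)$ has as a basis the elements
\[\pi(\phi_1)\rtimes\Pi(\phi^+,\phi^-),\qquad\phi=\phi_1\oplus\phi^+\oplus\phi^-\oplus\phi_1^*,\quad(\phi^+,\phi^-)\in\mathcal P(G_0,\Ql).\]
Here $\phi_1$ is taken up to replacing summands by their images under $*$. In particular, the $\Pi(\phi^+,\phi^-)$ for $G$ span $\RB(G,\Ql)$.
\end{lemma}
\begin{proof}
View $s\in A_\phi$ as a set of summands, and let $\phi^-$ and $\phi^+$ be the sums of the summands in $s$ and in $s+z_\phi$. What remains of $\phi$ has the form $\phi_1\oplus\phi_1^*$. Every decomposition in the statement arises in this way. Replacing $s$ by $s+z_\phi$ exchanges $\phi^+$ and $\phi^-$, and these are equal exactly when $z_\phi=0$.

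If $z_\phi=0$ and $e=-1$, both families are empty. Otherwise the functions $\chi\mapsto\chi(s)$, for $s$ modulo $z_\phi$, form a basis of the functions on the set of enhancements. By (E1), $\sum_\chi\chi(s)\pi(\phi,\chi)=\pi(\phi_1)\rtimes\Pi(\phi^+,\phi^-)$. The last assertion follows from the Langlands classification.
\end{proof}

\section{Brauer distributions}\label{brauer}

\subsection{Notations}

In this section $\Gamma$ is one of two groups.
\begin{enumerate}[(a)]
\item $\Gamma=G$. We put $\Gamma^0=\Gamma^\natural=G$.
\item $\Gamma=\GL_d(E)\rtimes\langle\theta\rangle$, for any $d\geq 1$, where $\theta$ is the pinned involution given by conjugate inverse transpose. We put $\Gamma^0=\GL_d(E)$ and $\Gamma^\natural=\Gamma^0\theta$.
\end{enumerate}
In case (b), $\sgn$ is the nontrivial character of $\Gamma/\Gamma^0$, and the standard parabolic subgroups are the groups $Q\rtimes\langle\theta\rangle$ with $Q$ standard and $\theta$-stable. We let $\RR^\natural(R)$ be the subspace of $\RR(\Gamma,R)$ on which twisting by $\sgn$ acts as $-1$, and $\II^\natural(R)$ its intersection with the span of the induced representations. In case (a) we put $\RR^\natural=\RR$ and $\II^\natural=\II$.

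A strongly regular element of $\Gamma^\natural$ is \emph{elliptic} if its centralizer in $\Gamma^0$ is compact. Elliptic elements are compact, and we write $\Gamma^\natural_{\el,\ell'}$ for the set of $\ell$-regular ones. Characters are locally integrable \cite{Cl}, and those of $\II^\natural(\Ql)$ vanish on the elliptic elements.

For an $F$-analytic manifold $Y$, let $\HH(Y)$ be the $\OO$-module of compactly supported measures which are locally $\OO$-multiples of Haar measure in a chart. Then $\HH=\HH(\Gamma)$ is the Hecke algebra. An open pro-$p$ subgroup $U$ defines an idempotent $e_U\in\HH$.

For an endomorphism $u$ of a finite dimensional $\Fl$-vector space, let $\beta(u)\in\OO$ be the sum of the Teichm\"uller lifts of its eigenvalues, with multiplicity. If $f$ is a square matrix over $\HH$ and $y$ is an admissible $\Fl$-representation, then $f$ acts with finite rank on a power of $y$. We write $\beta(f\mid y)$ for the corresponding sum, and extend it linearly in $y$.

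\subsection{Construction}

Fix a faithful algebraic representation $V$ of $\Gamma$ over $F$ which contains the trivial representation. For $g\in\Gamma$ write $V=\bigoplus V_\lambda$, where the eigenvalues of $g$ on $V_\lambda$ have absolute value $\lambda$. Such decompositions are functorial and compatible with tensor products. So this one comes from a rational cocharacter $\mu_g$ defined over $F$, which is trivial exactly when $g$ is compact. Let $M$ be the centralizer of $\mu_g$ in $\Gamma$. Let $N$ and $\bar N$ be the associated unipotent subgroups, contracted by $g$ and by $g^{-1}$ respectively.

We call $g$ \emph{$\ell$-regular} if its conjugation action on $\bigoplus\End(V_\lambda)$ is a compact $\ell$-regular automorphism. For compact $g$ this agrees with the previous definition, since $V$ contains the trivial representation. The $\ell$-parts of the pro-orders of compact subgroups of $\GL(\End V)$ are bounded. Hence there is $c\geq0$ such that
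\begin{equation}\label{c}
g^{\ell^j}\text{ is $\ell$-regular for all $g\in\Gamma$ and all $j\geq c$.}
\end{equation}

Choose norms on the $V_\lambda$ such that $\|gv\|=\lambda\|v\|$, give $V$ the maximum norm, and set $U_i=\{u\in\Gamma:\|u-1\|\leq q^{-i}\}$. For large $i$, the pro-$p$ group $U=U_i$ lies in the open set $\bar N(M\cap\Gamma^0)N$. Gaussian elimination in $\GL(V)$ then gives $U=\bar N_UM_UN_U$, where the factors are the intersections of $U$ with $\bar N$, $M$ and $N$. We call such a pair $(g,U)$ \emph{adapted}, and put $b(g,U)=e_Uge_U$. We record three facts.

\begin{enumerate}[(i)]
\item Every $h\in gM_U$ has $\mu_h=\mu_g$, and $(h,U_j)$ is adapted for $j\geq i$. The element $h$ is $\ell$-regular if and only if $g$ is, since $M_U$ is a pro-$p$ group normalized by $g$.
\item We have $gN_Ug^{-1}\subseteq N_U$ and $g^{-1}\bar N_Ug\subseteq\bar N_U$. For $m\geq1$ the pair $(g^m,U)$ is adapted, and $b(g,U)^m=b(g^m,U)$.
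\item Let $y$ be admissible, with unnormalized Jacquet module $y_N$. The map $y^U\to(y_N)^{M_U}$ is onto and intertwines $b(g,U)$ with $g$, and $b(g,U)$ is nilpotent on its kernel. This is Jacquet's lemma; see \cite{Cas} and \cite[II.3]{V96}. Hence $\beta(b(g,U)\mid y)=\beta(g\mid(y_N)^{M_U})$.
\end{enumerate}

\begin{prop}\label{distribution}
The elements $b(g,U)$ span $\HH$ modulo commutators. For each finite length $\Fl$-representation $y$ of $\Gamma$, there is a unique conjugation invariant $\OO$-linear form $B_y:\HH\to\OO$ such that
\[B_y(b(g,U))=\begin{cases}\beta(b(g,U)\mid y)&\text{if $g$ is $\ell$-regular,}\\0&\text{otherwise.}\end{cases}\]
\end{prop}
\begin{proof}
Fix $\mu=\mu_g$. The set $Y_\mu=\{m\in M:\mu_m=\mu\}$ is open in $M$ by (i). Let $\Gamma_\mu$ be the set of its conjugates. The map
\[\kappa:\Gamma\times Y_\mu\to\Gamma_\mu,\qquad(x,m)\mapsto xmx^{-1},\]
is a submersion, because $\Ad(m)-1$ is invertible on $\operatorname{Lie}\Gamma/\operatorname{Lie}M$. An element conjugating one point of $Y_\mu$ to another fixes $\mu$, so $\kappa$ is a principal $M$-bundle. Thus $\Gamma$ is a disjoint union of open sets $\Gamma_\mu$.

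For a principal bundle, integration along the fibres identifies the coinvariants of $\HH$ of the total space with $\HH$ of the base. Applying this to $\kappa$ and to the projection onto $Y_\mu$, we get
\begin{equation}\label{descent}
\HH(Y_\mu)_M\simeq\HH(\Gamma_\mu)_\Gamma,\qquad f\mapsto\kappa_*(e_U\otimes f).
\end{equation}

This map sends $ge_{M_U}$ to $b(g,U)$. Indeed, $\kappa$ induces an injection of $U\times^{M_U}gM_U$ into $UgU$. Its Jacobian is constant, equal to
\[|\det(\Ad(g^{-1})\mid\operatorname{Lie}N)|=[N_U:gN_Ug^{-1}]=[UgU:U].\]
The image is therefore a compact open subset of $UgU$ of full volume. So it is $UgU$, and the direct image is the uniform probability measure on it. By (i), the measures $ge_{M_U}$ span $\HH(Y_\mu)$. The difference of two conjugate elements of $\HH$ is a commutator, so the spanning and uniqueness assertions follow.

For existence, put $\sigma=y_N$, and let $(g,U_i)$ be adapted with $g$ $\ell$-regular. Write $M_j=M\cap U_j$. For $j\geq i$, the image $\mathcal G$ of $\langle g\rangle M_i$ in $\GL(\sigma^{M_j})$ is finite. The element $g$ acts on $M_i/M_j$ with order prime to $\ell$, so the $\ell$-part of its image is central in $\mathcal G$. Hence $\mathcal G$ is the product of an $\ell$-group and a group $\mathcal G'$ of order prime to $\ell$. The function $\beta$ on $\mathcal G$ is the inflation of the Brauer character of $\sigma^{M_j}$ on $\mathcal G'$, which is an ordinary character.

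Let $h\in gM_i$, and let $J$ be a subgroup between $M_j$ and $M_i$ normalized by $h$. The average of this character over $hJ$ is $\beta(h\mid\sigma^J)$. It follows that there is a linear form on $\HH(gM_i)$ such that
\[he_J\longmapsto\beta(h\mid\sigma^J)\]
for every $h\in gM_i$ and every open $J\subseteq M_i$ normalized by $h$. This formula does not involve the norm on $V$. So these forms agree on overlaps and are compatible with conjugation by $M$. Extending by zero on the elements which are not $\ell$-regular, we obtain an $M$-invariant form on $\HH(Y_\mu)$. We transport it by \eqref{descent} and apply (iii).
\end{proof}

We extend $B_y$ linearly in $y$, and to $\HH\otimes\Ql$. The defining formula has two consequences. In case (b), $B_y$ is supported on $\Gamma^\natural$ when $y\in\RR^\natural(\Fl)$. In both cases, if $y=r_\ell(X)$, then $B_y$ equals $\Theta_X$ on the compact $\ell$-regular elements, and vanishes on the other compact elements.

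\subsection{A congruence}

For a square matrix $f$ over $\HH$, let $\Tr f\in\HH$ be the sum of its diagonal entries.

\begin{prop}\label{congruence}
Let $y$ be a finite length $\Fl$-representation of $\Gamma$. For every such $f$ and every $j\geq0$,
\[B_y(\Tr f^{\ell^j})-\beta(f^{\ell^j}\mid y)\in\ell^{\,j+1-c}\OO.\]
\end{prop}
\begin{proof}
Let $\mathcal W_i$ be a set of representatives, up to rotation, for the words of length $\ell^i$ in two letters which are not proper powers. Grouping words by rotation gives, in any ring and modulo commutators,
\begin{equation}\label{necklace}
(u+v)^{\ell^j}\equiv u^{\ell^j}+v^{\ell^j}+\sum_{i=1}^j\ell^i\sum_{w\in\mathcal W_i}w(u,v)^{\ell^{j-i}}.
\end{equation}
Apply this to matrices over $\OO$ with $v\equiv0\bmod\ell$. Since $i+\ell^{j-i}\geq j+1$, we find that $\tr u^{\ell^j}$ modulo $\ell^{j+1}$ depends only on the reduction $\bar u$. Choosing a lift of $\bar u$ which is conjugate to a triangular matrix with Teichm\"uller diagonal entries, we get
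\[\tr u^{\ell^j}\equiv\beta(\bar u^{\ell^j})\pmod{\ell^{j+1}}.\]
So \eqref{necklace} holds modulo $\ell^{j+1}$ after applying $\beta$ to each power.

Let $\delta_j(f)$ be the difference in the statement, viewed as a function on the ring of finitely supported infinite matrices over $\HH$. We have shown that
\[\delta_j(u+v)\equiv\delta_j(u)+\delta_j(v)+\sum_{i=1}^j\ell^i\sum_{w\in\mathcal W_i}\delta_{j-i}(w(u,v))\pmod{\ell^{j+1}}.\]
We argue by induction on $j$, the statement being empty for $j<c$. By induction, $\delta_j$ is additive modulo $\ell^{j+1-c}$. Also $\delta_j(uv)=\delta_j(vu)$. By Proposition \ref{distribution}, it is then enough to treat $f=\alpha\,b(g,U)$ with $\alpha\in\OO$. This case follows from (ii), \eqref{c} and the formula defining $B_y$, since $\alpha^{\ell^j}$ is congruent to its Teichm\"uller representative modulo $\ell^{j+1}$.
\end{proof}

\subsection{Elliptic elements}

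For a standard parabolic subgroup $Q$ of $\Gamma$, let $T_Q$ be the Jacquet functor for $Q$ followed by induction from $Q$. The normalizations cancel, so $T_Q$ is defined over $\OO$. By the combinatorial lemma of \cite[\S5]{BDK}, and its twisted form \cite{Ro,HL}, there are rational numbers $c_Q$ such that
\[A=1+\sum_{Q\neq\Gamma}c_QT_Q\]
annihilates $\II^\natural(\Ql)$. The same formula defines $A$ over $\Fl$, and $y-Ay\in\II^\natural(\Fl)$ for $y\in\RR^\natural(\Fl)$.

\begin{lemma}\label{adjoint}
Let $U\subseteq\Gamma^0$ be an open pro-$p$ subgroup and $f\in e_U\HH e_U$. There are elements $f_j\in\HH\otimes\Ql$, for $j\geq0$, such that:
\begin{enumerate}[(1)]
\item $\Theta_X(f_j)=\Theta_{AX}(f^{\ell^j})$ for all $X\in\RR(\Gamma,\Ql)$;
\item $B_y(f_j)-\beta(f^{\ell^j}\mid Ay)$ tends to $0$ in $\Ql$ as $j\to\infty$, for all $y\in\RR(\Gamma,\Fl)$.
\end{enumerate}
\end{lemma}
\begin{proof}
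Let $N_Q$ be the unipotent radical of $Q$. The functor $\pi\mapsto(T_Q\pi)^U$ on smooth $\OO\Gamma$-modules is a finite sum of functors $\pi\mapsto(\pi_{N_Q})^J$, with $J$ open and pro-$p$ in the Levi subgroup. These are corepresentable by second adjointness over $\OO$ \cite[Corollary 1.3]{DHKM}, followed in case (b) by induction from $\Gamma^0$ to $\Gamma$.

Our functor is exact and commutes with direct sums. So it is corepresented by a finitely generated projective module, which is a direct summand of some $(\HH e_{U'})^m$. By Yoneda's lemma, $f$ comes from an endomorphism of this module. Extending it by zero, we obtain a matrix $f_Q$ over $\HH$. For every admissible $\pi$ over $\Ql$ or $\Fl$, the nonzero eigenvalues of $f_Q$ on $\pi^m$ are those of $f$ on $T_Q\pi$, with multiplicities. Put
\[f_j=f^{\ell^j}+\sum_Qc_Q\Tr f_Q^{\ell^j}.\]
Then (1) is clear, and (2) follows from Proposition \ref{congruence}.
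\end{proof}

We will use the following observation. If $z\in\RR(\Gamma,\Fl)$ satisfies
\begin{equation}\label{detect}
\beta(f^{\ell^j}\mid z)\to0\quad\text{for all }f\in e_U\HH e_U,
\end{equation}
then no irreducible $\pi$ with $\pi^U\neq0$ occurs in $z$. Indeed, by the Jacobson density theorem we can choose $f$ acting as a rank one idempotent on $\pi$, and as zero on the other constituents of $z$. Then $\beta(f^{\ell^j}\mid z)$ is the coefficient of $\pi$.

We also use the density theorem: for a test function $h$ on $\Gamma^\natural$, the following are equivalent.
\begin{itemize}
\item All characters vanish on $h$.
\item All strongly regular orbital integrals of $h$ vanish.
\item All invariant distributions vanish on $h$.
\end{itemize}
This holds for Levi subgroups as well. See \cite{Ka}, and \cite{KR,HL} in the twisted case. Call $h$ \emph{cuspidal} if the characters of $\II^\natural(\Ql)$ vanish on it. By density for the Levi subgroups and parabolic descent, the non-elliptic strongly regular orbital integrals of a cuspidal function vanish.

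\begin{prop}\label{criterion}
Let $X\in\RR^\natural(\Ql)$ be integral. If $\Theta_X$ vanishes on $\Gamma^\natural_{\el,\ell'}$, then $r_\ell(X)\in\II^\natural(\Fl)$.
\end{prop}
\begin{proof}
Put $y=r_\ell(X)$, and let $h$ be cuspidal. The compact elements form an invariant open and closed set containing the elliptic ones. So the restriction of $h$ to the non-compact elements has no nonzero strongly regular orbital integral, and $B_y$ vanishes on it. Hence $B_y(h)$ is the integral of $\Theta_Xh$ over the compact $\ell$-regular elements. By the Weyl integration formula only $\Gamma^\natural_{\el,\ell'}$ contributes, so $B_y(h)=0$.

For any $U$ and $f$, the restriction of $f_j$ to $\Gamma^\natural$ is cuspidal by Lemma \ref{adjoint}(1). Since $B_y$ is supported on $\Gamma^\natural$, we get $B_y(f_j)=0$. By Lemma \ref{adjoint}(2), $Ay$ satisfies \eqref{detect} for every $U$. Hence $Ay=0$, and $y\in\II^\natural(\Fl)$.
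\end{proof}

\begin{prop}\label{onto}
For every $y\in\RR(G,\Fl)$ there is an integral $Y\in\RR(G,\Ql)$ such that $y-r_\ell(Y)\in\II(G,\Fl)$.
\end{prop}
\begin{proof}
Choose $r$ bounding the depth of the constituents of $Ay$. Choose $U$ so small that all irreducible representations of depth at most $r$ have $U$-fixed vectors. Let $\mathfrak S$ be the finite set of Bernstein components over $\Ql$ which contain a representation with $U$-fixed vectors. Let $\mathcal C$ be the space of cuspidal functions on which all characters outside $\mathfrak S$ vanish.

The centre of $G$ is compact, so the $\mathfrak S$-part of $\RB(G,\Ql)$ is finite dimensional \cite[Theorem 3.1]{BDK}. By Lemma \ref{fourier}, it is spanned by integral representations. By density, $B_y$ vanishes on each element of $\mathcal C$ on which the characters of these representations vanish. So there is an integral $X$ such that $B_y=\Theta_X$ on $\mathcal C$.

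The operator $A$ preserves cuspidal supports over $\Ql$. Hence $AX$ is integral, and $f_j\in\mathcal C$ for all $f\in e_U\HH e_U$. Therefore
\[B_y(f_j)=\Theta_X(f_j)=\Theta_{AX}(f^{\ell^j}).\]
For any $\ell$-adic integer $\alpha$ in $\Ql$, the difference between $\alpha^{\ell^j}$ and its Teichm\"uller representative tends to $0$. So $\Theta_{AX}(f^{\ell^j})-\beta(f^{\ell^j}\mid r_\ell(AX))\to0$. By Lemma \ref{adjoint}(2), $Ay-r_\ell(AX)$ satisfies \eqref{detect}. It thus has no constituent of depth at most $r$.

The decomposition by depth is defined over $\mathbb Z[1/p]$ \cite[Appendix A]{D09}, so it commutes with $r_\ell$. Let $Y$ be the part of $AX$ of depth at most $r$. Then $Ay=r_\ell(Y)$.
\end{proof}

\section{General linear groups}

\subsection{Multisegments}

Let $\rho(\Psi)$ be the supercuspidal representation attached to $\Psi$. By \cite[Theorem 1.6]{V01}, the map $\Psi\mapsto\rho(\Psi)$ is a bijection over $\Fl$ as well, and $r_\ell(\rho(\widetilde\Psi))=\rho(\Psi)$. We attach to $\Psi\boxtimes S_a$ the segment
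\[(\nu^{(1-a)/2}\rho(\Psi),\dots,\nu^{(a-1)/2}\rho(\Psi)).\]
This identifies parameters with supercuspidal multisegments.

Let $I(\phi)$ be the product of the Zelevinsky representations $Z(\Delta)$ of the segments of $\phi$. We use the following results of \cite[Chapter V]{V98} and \cite[\S9]{MS}; see also \cite[\S2]{D12}.
\begin{itemize}
\item There is a bijection $\phi\mapsto Z(\phi)$ from parameters of dimension $d$ to $\Irr(\GL_d(E),R)$.
\item The class $I(\phi)-Z(\phi)$ is a sum of classes $Z(\phi')$, for which a certain partition of $d$ attached to $\phi'$ is strictly smaller than that attached to $\phi$. This partition depends only on the pairs $(\dim\Psi_i,a_i)$.
\item For a $\V$-parameter $\phi$, we have $r_\ell(I(\tphi))=I(\phi)$.
\end{itemize}
Thus the $I(\phi)$ form a basis of $\RR(\GL_d(E),R)$. Those with $\phi$ decomposable form a basis of the induced part.

Put $\St(\Psi,a)=r_\ell(\pi(\widetilde\Psi\boxtimes S_a))$. The representation $\pi(\widetilde\Psi\boxtimes S_a)$ is $\pm I(\widetilde\Psi\boxtimes S_a)$ plus a combination of products of shorter segments. We deduce the following.

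\begin{lemma}\label{GL}
The $\St(\Psi,a)$ with $a\dim\Psi=d$ form a basis of $\RB(\GL_d(E),\Fl)$. Products of such classes span $\RR(\GL_d(E),\Fl)$.
\end{lemma}

\subsection{The twisted group}

Let $\Gamma$ be as in case (b). The involution $\theta$ sends the class $I(\phi)$ to $I(\phi^*)$. This is true over $\Ql$, and so over $\Fl$ by reduction. By induction on the partition, $\theta$ sends $Z(\phi)$ to $Z(\phi^*)$.

For a representation $\pi$ of $\Gamma$, put $\pi^\natural=\pi-\pi\otimes\sgn$. Choosing an extension to $\Gamma$ of each $\theta$-stable $Z(\phi)$, we obtain a basis $Z(\phi)^\natural$ of $\RR^\natural(R)$, indexed by the $\phi$ with $\phi^*=\phi$.

Write such an $\ell$-adic parameter as $\phi_1\oplus\phi_0\oplus\phi_1^*$ with $\phi_0$ discrete. The representation $I(\phi_0)$ is irreducible, as its segments are unlinked, and it is $\theta$-stable. Extend $I(\phi_1)\otimes I(\phi_0)\otimes I(\phi_1)^\theta$ to the corresponding Levi subgroup of $\Gamma$, induce to $\Gamma$, and apply $\natural$. Call the result $I^\natural(\phi)$. Up to sign it does not depend on the choices, since induction in the twisted Grothendieck group is invariant under the $\theta$-fixed Weyl group \cite{Ro,HL}. For a $*$-stable $\V$-parameter, put $I^\natural(\phi)=r_\ell(I^\natural(\tphi))$.

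\begin{lemma}\label{twistedbasis}
The $I^\natural(\phi)$ form a basis of $\RR^\natural(R)$. Those with $\phi$ not discrete form a basis of $\II^\natural(R)$.
\end{lemma}
\begin{proof}
The representation defining $I^\natural(\phi)$ has class $I(\phi)$ on $\GL_d(E)$. It therefore contains exactly one extension of $Z(\phi)$, with multiplicity one. Constituents which are reducible on $\GL_d(E)$ are killed by $\natural$. So $I^\natural(\phi)$ is $\pm Z(\phi)^\natural$ plus terms with smaller partition, which proves the first assertion.

The space $\II^\natural(R)$ is spanned by classes induced from a class $\tau$ of some $\GL_a(E)$ with $a\geq1$ and a twisted class of $\GL_{d-2a}(E)$. Expand $\tau$ in the $I(\phi_1)$ and the twisted class in the $I^\natural(\phi')$. Each resulting term is $\pm I^\natural(\phi_1\oplus\phi'\oplus\phi_1^*)$. Over $\Fl$, this last equality is the reduction of the $\ell$-adic one, because lifting commutes with $*$.
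\end{proof}

For a discrete $\ell$-adic parameter $\phi$, let $\Theta^\natural_\phi$ be the character on $\Gamma^\natural$ of an extension of the tempered representation $\pi(\phi)$.

\begin{prop}\label{twisted}
On $\Gamma^\natural_{\el,\ell'}$, the functions $\Theta^\natural_{\tphi}$, for $\phi$ a discrete $\V$-parameter, are linearly independent. Their span contains $\Theta^\natural_{\phi'}$ for every discrete $\ell$-adic parameter $\phi'$.
\end{prop}
\begin{proof}
Over $\Ql$, the proof of Lemma \ref{twistedbasis} also works with the Langlands classification in place of Zelevinsky's. So the $\pi(\phi')^\natural$ and the $I^\natural(\phi')$, for $\phi'$ discrete, are two bases of $\RR^\natural(\Ql)/\II^\natural(\Ql)$. This quotient is graded by cuspidal support, and a discrete parameter is determined by its cuspidal support. Hence, on elliptic elements, $\Theta^\natural_{\phi'}$ is a nonzero multiple of the character of $I^\natural(\phi')$. We may therefore work with the latter, which is integral.

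Suppose that a combination of the $I^\natural(\tphi)$, with $\phi$ discrete, has character zero on $\Gamma^\natural_{\el,\ell'}$. By Proposition \ref{criterion}, its reduction lies in $\II^\natural(\Fl)$. By Lemma \ref{twistedbasis}, the combination is trivial.

For the second assertion, use Lemma \ref{twistedbasis} to write
\[r_\ell(I^\natural(\phi'))=\sum_\phi a_\phi\,r_\ell(I^\natural(\tphi)).\]
By \eqref{easy}, the corresponding identity of characters holds on $\Gamma^\natural_{\el,\ell'}$. The terms with $\phi$ not discrete are induced, so they vanish there.
\end{proof}

\section{The modular Langlands correspondence}

\subsection{Endoscopic transfer}

Let $\phi$ be discrete with all summands of one sign. Its \emph{type} $t$ consists of its dimension $m$, that sign and, if $E=F$ and the sign is $+1$, its determinant $\eta$. A $\V$-parameter has the same type as its lift. Each type defines a simple twisted endoscopic datum of $\GL_m(E)$, with quasi-split group
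\[H_t=\begin{cases}\SO_{m+1}&\text{if $E=F$ and the sign is $-1$,}\\
\Sp_{m-1}&\text{if $E=F$, the sign is $+1$ and $m$ is odd,}\\
\SO_m^\eta&\text{if $E=F$, the sign is $+1$ and $m$ is even,}\\
\Un_m&\text{if $E\neq F$.}\end{cases}\]
The centre of $H_t$ is compact, since no discrete parameter has the type of the split group $\SO_2$. An $\ell$-adic $\phi$ of type $t$ has a stable character $S_\phi$ on $H_t$. In the even orthogonal case it is invariant under the full orthogonal group.

The \emph{transfer} of a stable function $S$ from an endoscopic group is the function whose value at a strongly regular element $\delta$ is the sum of the $S(\gamma)$ over the stable classes $\gamma$ matching $\delta$, weighted by transfer factors and Weyl discriminants. We use the following facts.

\begin{enumerate}[(E1)]\setcounter{enumi}{1}
\item Let $\phi=\phi_+\oplus\phi_-$ be a discrete $\ell$-adic parameter, where $\phi_\pm$ has sign $\pm1$ and type $t_\pm$. Then $H_{t_+}\times H_{t_-}$ underlies an elliptic endoscopic datum of $\Gamma^\natural=\GL_d(E)\theta$. Distinct pairs of types give inequivalent data. Up to sign, $\Theta^\natural_\phi$ is the transfer of $S_{\phi_+}\otimes S_{\phi_-}$.
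\item Let $(\phi^+,\phi^-)$ be an $\ell$-adic discrete pair for $G$, of types $(t^+,t^-)$. Then $H_{t^+}\times H_{t^-}$ underlies an elliptic endoscopic datum of $G$. Distinct unordered pairs of types give inequivalent data. Up to a sign depending only on $G$, the character of $\Pi(\phi^+,\phi^-)$ is the transfer of $S_{\phi^+}\otimes S_{\phi^-}$.
\item In either setting, suppose we are given stable functions $S_H$ on finitely many inequivalent elliptic data $H$, invariant under the full orthogonal group on even orthogonal factors. If the sum of their transfers vanishes on the stable class of an elliptic $\delta$, then each $S_H$ vanishes at the elements matching $\delta$. There is one exception: if $H=H_t\times H_t$ in (E3), the conclusion holds for $S_H(\gamma_1,\gamma_2)+e\,S_H(\gamma_2,\gamma_1)$. Moreover, ellipticity is preserved by matching, and every sufficiently regular elliptic element of $H$ matches some $\delta$.
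\end{enumerate}

Statements (E2) and (E3) are \cite[Theorem 2.2.1]{A13} and \cite[Theorem 3.2.1]{Mok}, with \cite{KMSW,Ish} for inner forms. In (E3), the embedding of $L$-groups is the one whose composite with the standard representation is the sum of the embeddings attached to $t^+$ and $t^-$. Statement (E4) is Fourier inversion on the rational classes inside a stable class. It expresses the adjoint relations for transfer factors \cite[\S2]{A96}, \cite[I.4]{MW}, and these factors are given explicitly in \cite{Wa}.

\begin{lemma}\label{matching}
If elliptic elements $\gamma$ and $\delta$ match, then $\gamma$ is $\ell$-regular if and only if $\delta$ is.
\end{lemma}
\begin{proof}
A compact element is $\ell$-regular exactly when the residues of its eigenvalues have order prime to $\ell$. In the ordinary case, $\gamma$ and $\delta$ correspond under an isomorphism of tori.

In the twisted case, $\delta$ is conjugate over $\overline F$ to $x\theta$, with $x$ in the diagonal torus $T$. The element $\gamma$ corresponds to the image of $x$ in the coinvariants $T_\theta$. The map $T_\theta\to T$ given by $x\mapsto x\theta(x)$ has kernel killed by $2$, and it sends $\gamma$ to a conjugate of $\delta^2$. The lemma follows because $\ell$ is odd.
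\end{proof}

\begin{prop}\label{stable}
Fix a type $t$. On the $\ell$-regular elliptic elements of $H_t$, the functions $S_{\tphi}$, for $\phi$ a discrete $\V$-parameter of type $t$, are linearly independent. Their span contains $S_{\phi'}$ for every discrete $\ell$-adic parameter $\phi'$ of type $t$.
\end{prop}
\begin{proof}
By (E2) and Lemma \ref{matching}, a linear relation among the $S_{\tphi}$ transfers to one among the $\Theta^\natural_{\tphi}$ on $\Gamma^\natural_{\el,\ell'}$. By Proposition \ref{twisted}, it is trivial.

Given $\phi'$, the same proposition gives $\Theta^\natural_{\phi'}=\sum_\phi a_\phi\Theta^\natural_{\tphi}$ on $\Gamma^\natural_{\el,\ell'}$, where $\phi$ runs over all discrete $\V$-parameters of dimension $\dim\phi'$. Group the terms by endoscopic datum, using (E2). The terms with the same datum as $\phi'$ are those of type $t$. The set $\Gamma^\natural_{\el,\ell'}$ is a union of stable classes, so (E4) gives
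\[S_{\phi'}=\sum_{\phi\text{ of type }t}\pm a_\phi S_{\tphi}\]
on the sufficiently regular $\ell$-regular elliptic elements. These are dense among the regular ones, on which both sides are locally constant.
\end{proof}

\begin{corollary}\label{ellipticcharacters}
On $G_{\el,\ell'}$, the characters of the $\Pi(\tphi^+,\tphi^-)$, for $(\phi^+,\phi^-)\in\mathcal P(G,\Fl)$, form a basis of the space spanned by all characters of $G$.
\end{corollary}
\begin{proof}
By Lemma \ref{fourier}, this space is spanned by the characters of the $\Pi(\phi'^+,\phi'^-)$, for $\ell$-adic discrete pairs. Expand $S_{\phi'^+}$ and $S_{\phi'^-}$ by Proposition \ref{stable}, and transfer using (E3) and Lemma \ref{matching}. This proves that our family spans.

Now take a linear relation, and order its pairs so that those with the same unordered types have the same ordered types. By (E3) and (E4), it gives for each $(t^+,t^-)$ a relation on the $\ell$-regular elliptic elements of $H_{t^+}\times H_{t^-}$. If $t^+\neq t^-$, this is a relation among the $S_{\tphi^+}\otimes S_{\tphi^-}$. If $t^+=t^-$, it is a relation among the functions
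\[S_{\tphi^+}\otimes S_{\tphi^-}+e\,S_{\tphi^-}\otimes S_{\tphi^+}.\]
Both families are linearly independent by Proposition \ref{stable}, since the pairs with $\phi^+=\phi^-$ were omitted when $e=-1$.
\end{proof}

\subsection{The basis theorem}

\begin{thm}\label{basis}
\begin{enumerate}[(1)]
\item The classes $r_\ell(\Pi(\tphi^+,\tphi^-))$, for $(\phi^+,\phi^-)\in\mathcal P(G,\Fl)$, form a basis of $\RB(G,\Fl)$.
\item The classes $r_\ell(\pi(\tphi,\chi))$, for $(\phi,\chi)$ an enhanced $\V$-parameter for $G$, form a basis of $\RR(G,\Fl)$.
\end{enumerate}
\end{thm}
\begin{proof}
We argue by induction on $d$, the case of the trivial group being clear.

(1) By Proposition \ref{onto}, $\RB(G,\Fl)$ is spanned by reductions of integral elements $Y$. By Corollary \ref{ellipticcharacters}, there is a combination $Y'$ of the $\Pi(\tphi^+,\tphi^-)$ with the same character as $Y$ on $G_{\el,\ell'}$. Proposition \ref{criterion} gives $r_\ell(Y-Y')\in\II(G,\Fl)$. So our family spans.

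Suppose that a combination $X$ of the $\Pi(\tphi^+,\tphi^-)$ has $r_\ell(X)\in\II(G,\Fl)$. By the induction hypothesis and Lemma \ref{GL}, we have $r_\ell(X)=r_\ell(X')$, where $X'$ is a combination of representations properly induced from integral ones. By \eqref{easy}, $\Theta_X=\Theta_{X'}=0$ on $G_{\el,\ell'}$. By Corollary \ref{ellipticcharacters}, the combination is trivial.

(2) By Lemma \ref{fourier}, it is equivalent to prove that the classes
\begin{equation}\label{family}
\St(\Psi_1,a_1)\times\dots\times\St(\Psi_r,a_r)\rtimes r_\ell(\Pi(\tphi^+,\tphi^-))
\end{equation}
form a basis. Here $r\geq0$, the pair $(\phi^+,\phi^-)$ runs over $\mathcal P(G_0,\Fl)$, and the sequence of the $(\Psi_i,a_i)$ is taken up to permutations and replacements $\Psi_i\mapsto\Psi_i^*$. These operations do not change the class, as this is so for the $\ell$-adic lifts \cite[Lemma 5.4]{BDK}. The family spans by (1), Lemma \ref{GL} and induction.

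Suppose there is a nontrivial linear relation among the classes \eqref{family}. Among the terms which occur, choose one with $r$ minimal, and let $M$ be the Levi subgroup from which it is induced. We may write every term whose Levi subgroup is conjugate to $M$ as induced from $M$. Apply the Jacquet functor for $M$, and project to $\RB(M,\Fl)$.

By the geometric lemma \cite[II.2.18--19]{V96}, a term induced from $L$ contributes only if $M$ is contained in a conjugate of $L$. By minimality of $r$, this forces $L$ to be conjugate to $M$. A term induced from a class $\sigma$ of $M$ contributes
\[\sum_{w\in N_G(M)/M}w\sigma.\]
The space $\RB(M,\Fl)$ is the tensor product of the corresponding spaces for the factors of $M$. By Lemma \ref{GL} and (1), the inducing classes $\sigma$ in \eqref{family} with Levi subgroup $M$ form a basis of it. The group $N_G(M)/M$ permutes this basis: it permutes the general linear factors, replaces some $\Psi_i$ by $\Psi_i^*$, and fixes the classes of $G_0$. Distinct terms of \eqref{family} correspond to distinct orbits. Their contributions are therefore linearly independent, which is a contradiction.
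\end{proof}

\subsection{The $\V$-correspondence}

\begin{thm}\label{bijection}
There is a bijection $\V$ from $\Irr(G,\Fl)$ to the set of enhanced $\V$-parameters for $G$ such that $\pi$ occurs in $r_\ell(\pi(\tphi,\chi))$ whenever $\V(\pi)=(\phi,\chi)$.
\end{thm}
\begin{proof}
Let $\mathfrak Z$ be the centre of the category of smooth $\OO G$-modules. It acts on each irreducible $\Fl$-representation by a character. This character determines the depth, and the modules $\HH e_U$ are admissible over $\mathfrak Z$ \cite[Theorem 1.2]{DHKM}. So only finitely many irreducible representations have a given character.

The ring $\mathfrak Z$ acts by scalars on $\pi(\tphi,\chi)$ and preserves its stable lattices. Hence all constituents of $r_\ell(\pi(\tphi,\chi))$ have the same character of $\mathfrak Z$. The matrix of multiplicities
\[\big([r_\ell(\pi(\tphi,\chi)):\pi]\big)\]
is thus block diagonal, with finitely many $\pi$ in each block. By Theorem \ref{basis}, each block is square and has nonzero determinant. A nonzero term in the expansion of this determinant gives the required bijection on that block.
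\end{proof}

For an irreducible $R$-representation $\pi$ of $G$, let $\Phi_\pi$ be the semisimple $d$-dimensional representation of $\W_E$ obtained from its Fargues--Scholze parameter by the standard representation. The construction of \cite[Chapter IX]{FS} is integral. So if $\pi$ occurs in the reduction of an irreducible $\widetilde\pi$, then $\Phi_\pi=r_\ell(\Phi_{\widetilde\pi})$.

\begin{corollary}\label{count}
Suppose that, for each tempered representation $\pi(\phi',\chi)$ of $G$, the parameter $\Phi_{\pi(\phi',\chi)}$ is the representation of $\W_E$ underlying $\phi'$. For unitary and odd special orthogonal groups this is proved in \cite{DvHKZ}. Then $\V(\pi)=(\phi,\chi)$ implies that $\Phi_\pi$ underlies $\phi$. For every semisimple $\Fl$-representation $\Phi$ of $\W_E$,
\[\#\{\pi\in\Irr(G,\Fl):\Phi_\pi=\Phi\}=\sum_\phi\#\{\chi\in\widehat{A_\phi}:\chi(z_\phi)=e\},\]
where $\phi$ runs over the $\V$-parameters for $G$ with underlying representation $\Phi$.
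\end{corollary}
\begin{proof}
The representation underlying $\tphi$ reduces to the one underlying $\phi$. Now apply Theorem \ref{bijection}.
\end{proof}

We end with the smallest example in which a component group and a non-banal prime interact.

\begin{ex}
Let $G=\Sp_2(F)=\operatorname{SL}_2(F)$ with $\ell\mid q+1$. Modulo $\ell$, the character $\nu$ is the unramified quadratic character $\eta$. Two $\V$-parameters for $G$ have underlying representation $1\oplus\eta\oplus\eta$. One is $1\boxtimes S_3$, which has one enhancement. The other is $1\oplus\eta\oplus\eta$ with zero Deligne operator, which has two.

The corresponding tempered representations are the Steinberg representation $\St$ and the two summands $\pi^\pm$ of the principal series induced from $\eta$. The reduction of this principal series contains the trivial representation twice, and two distinct cuspidal representations $\pi_1$ and $\pi_2$ (see \cite{HV}). With a suitable numbering,
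\[r_\ell(\St)=1+\pi_1+\pi_2,\qquad r_\ell(\pi^+)=1+\pi_1,\qquad r_\ell(\pi^-)=1+\pi_2.\]
These form a basis of the span of $1$, $\pi_1$ and $\pi_2$, as Theorem \ref{basis} requires. Passing to Aubert duals replaces $\St$ by the trivial representation and exchanges $\pi^\pm$, which makes the matrix unitriangular.
\end{ex}

\end{document}
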